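\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remk}{Remark}[section]

\newcommand{\M}{\mathbb M}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}

\begin{document}

\title[Uniqueness and convexity for gradient diffusion systems]{Uniqueness for gradient diffusion systems is equivalent to convexity of the energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the initial-boundary value problem for $u_t=\dv DF(Du)$, where $F$ is any smooth strongly rank-one convex function of $m\times n$ matrices that equals the Dirichlet integrand outside a bounded set. We prove that solutions are unique for all Lipschitz data if and only if the energy is convex on every Dirichlet class. For $m=n=2$ this means that $F$ is convex up to a multiple of the determinant. For every other $F$, a dense set of data admit a continuum of solutions that are smooth at positive times and obey the energy identity. The proof combines convex integration of the boundary values of smooth equilibria with Runge approximation to produce an unstable self-similar solution.
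\end{abstract}

\maketitle

\section{Introduction}

Fix integers $m,n\ge1$ and a smooth bounded domain $\Omega\subset\R^n$, and write $\Omega_T=\Omega\times(0,T)$. A smooth function $F$ on the space $\M^{m\times n}$ of real matrices defines the energy $I(u)=\int_\Omega F(Du)\,dx$ and the flux $\sigma=DF$. The gradient flow of $I$ with datum $u_0\colon\bar\Omega\to\R^m$ is the problem
\begin{equation}\label{ibvp}
\begin{cases}
u_t=\dv\sigma(Du)&\text{in }\Omega_T,\\
u(x,t)=u_0(x)&\text{if }x\in\partial\Omega\text{ or }t=0.
\end{cases}
\end{equation}
A \emph{weak solution} will be a function $u\in H^1(\Omega_T;\R^m)$ with bounded spatial gradient $Du$ that satisfies the equation in distributions and takes the data as a trace. We call it \emph{regular} if it is smooth on $\bar\Omega\times(0,T]$ and
\[
I(u(\cdot,t))+\int_0^t\!\!\int_\Omega|u_t|^2=I(u_0)\qquad(0<t\le T).
\]

For a symmetric operator $\A$ on $\M^{m\times n}$ put $\A[B]=\langle\A B,B\rangle$. We always assume that the system is \emph{strongly parabolic}: for some $\nu>0$,
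\begin{equation}\label{LH}
D^2F(A)[p\otimes\alpha]\ge\nu|p|^2|\alpha|^2\qquad\forall\,A\in\M^{m\times n},\ p\in\R^m,\ \alpha\in\R^n.
\end{equation}
Except in Theorems \ref{forced} and \ref{general}, we also assume that for some $R>0$
\begin{equation}\label{inf}
F(A)=\tfrac12|A|^2\qquad\text{whenever }|A|\ge R.
\end{equation}

Uniqueness for (\ref{ibvp}) is classical when $\sigma$ is monotone \cite{Br}. In the other direction, Yan \cite{Y0} obtained nonuniqueness by convex integration under a hypothesis on $T_N$-configurations, Condition (OC). This hypothesis and its variants have been verified for specially constructed polyconvex functions by Yan \cite{Y1,Y2} and by Guo, Kim \& Yan \cite{GKY}. An earlier example with a force is due to M\"uller, Rieger \& \v Sver\'ak \cite{MRS}. These results leave a wide gap between the fluxes known to give uniqueness and those known not to. They also leave open whether regularity or energy dissipation restores uniqueness. The solutions in \cite{Y2} are nowhere $C^1$ and gain energy, while Laux \cite{La} has proved weak-strong uniqueness for dissipative solutions when $F$ is strongly quasiconvex.

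We close this gap for the class (\ref{LH})--(\ref{inf}). Define the \emph{least Hessian} of $F$ by
\[
\Gamma(B)=\min_{A\in\M^{m\times n}}D^2F(A)[B].
\]
We say that $F$ satisfies \emph{Condition (C)} if $\int\Gamma(D\phi)\,dx\ge0$ for all $\phi\in C_c^\infty(\R^n;\R^m)$.

\begin{thm}\label{main}
Assume $(\ref{LH})$ and $(\ref{inf})$. The following statements are equivalent.
\begin{itemize}
\item[(a)] For every Lipschitz $u_0$ and every $T>0$, problem $(\ref{ibvp})$ has at most one weak solution.
\item[(b)] For every Lipschitz $u_0$ and every $T>0$, it has at most one regular solution.
\item[(c)] $I$ is convex on $u_0+W^{1,\infty}_0(\Omega;\R^m)$ for every Lipschitz $u_0$.
\item[(d)] $F$ satisfies Condition \emph{(C)}.
\end{itemize}
If $m=n=2$, they are also equivalent to
\begin{itemize}
\item[(e)] $F-\lambda\det$ is convex for some $\lambda\in\R$.
\end{itemize}
\end{thm}

The determinant does not contribute to the equation. Thus for $m=n=2$ uniqueness holds only if the system can be written with a monotone flux.

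The implications (d)$\Rightarrow$(c)$\Rightarrow$(a)$\Rightarrow$(b) and the equivalence of (d) and (e) are proved in Section \ref{s-C}. The main implication (b)$\Rightarrow$(d) is contained in the next result.

\begin{thm}\label{dense}
Assume $(\ref{LH})$ and $(\ref{inf})$, and suppose that Condition \emph{(C)} fails. Let $g\in C^\infty(\bar\Omega;\R^m)$ and $x_0\in\Omega$. There are data $u_0^k$, bounded in $W^{1,\infty}$, smooth on $\bar\Omega\setminus\{x_0\}$ and equal to $g$ on $\partial\Omega$, such that $u_0^k\to g$ in $W^{1,p}$ for all $p<\infty$ and, for some $T_k>0$, problem $(\ref{ibvp})$ with datum $u_0^k$ has a continuum of regular solutions on $\Omega_{T_k}$.
\end{thm}

This will follow from Theorems \ref{general} and \ref{profile}. One consequence is that closeness to the heat equation does not give uniqueness.

\begin{cor}\label{heat}
Let $m,n\ge2$ and $\epsilon>0$. There is an $F$ satisfying $(\ref{LH})$ and $(\ref{inf})$ whose gradient flow has the form
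\[
u^i_t=\Delta u^i+\sum_{j,k,l}a^{ij}_{kl}(Du)\,u^j_{x_kx_l},\qquad a^{ij}_{kl}\in C_c^\infty(\M^{m\times n}),\quad|a^{ij}_{kl}|\le\epsilon,
\]
and for which the conclusion of Theorem \ref{dense} holds.
\end{cor}

\begin{proof}
Let $J(A)=a_{11}a_{22}-a_{12}a_{21}$. Take a smooth $\chi$ equal to $3$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and put $F(A)=\frac12|A|^2+\chi(\eta\log|A|)J(A)$. Then
\[
D^2F(A)[B]=|B|^2+2\chi(\eta\log|A|)J(B)+O(\eta)|B|^2,
\]
with a remainder compactly supported in $A$. The middle term vanishes on rank-one matrices, so it drops out of the equation in nondivergence form. For small $\eta$ this gives (\ref{LH}) and the stated form. Moreover $\Gamma(B)\le\min\{|B|^2,|B|^2+6J(B)\}$. With $C_i=e_i\otimes e_i$ we get $\Gamma(C_1+C_2)+\Gamma(C_1-C_2)\le2-4<0$. By Lemma \ref{lam}, Condition (C) fails.
\end{proof}

If a force is admitted, no hypothesis at infinity is needed.

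\begin{thm}\label{forced}
Assume only $(\ref{LH})$. The problem $u_t=\dv\sigma(Du)+f$ with zero initial-boundary data has at most one weak solution for all $T>0$ and all $f\in L^2(\Omega_T;\R^m)$ if and only if \emph{(c)} holds.
\end{thm}

\begin{remk}
Hypothesis (\ref{inf}) does not restrict the local shape of $F$. Given $F_0$ satisfying (\ref{LH}) and $r>0$, take a regularized maximum of $F_0$ and $K(|A|^2-(r+1)^2)$ on $|A|\le r+2$, with $K$ large, and continue it by the quadratic function. The result equals $F_0$ on $|A|\le r$. Up to a positive factor and an additive constant, it satisfies (\ref{LH}) and (\ref{inf}). Our solutions do use the region $|A|>R$, however, and we do not know whether (\ref{inf}) can be dropped from Theorem \ref{main}. Their time derivative is unbounded near $(x_0,0)$.
\end{remk}

Convexity of the functional, as in (c), is the \emph{integral convexity} of B\"ogelein, Dacorogna, Duzaar, Marcellini \& Scheven \cite{BDDMS}. They showed that it characterizes the existence of variational solutions, which are defined by a variational inequality; see also Kim \& Yan \cite{KY}. Inequalities related to Condition (C) are studied by Bevan, Kru\v z\'ik \& Valdman \cite{BKV}. To our knowledge, convexity was not known to be necessary for uniqueness.

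The idea of deriving nonuniqueness from an unstable self-similar solution is taken from Jia \& \v Sver\'ak \cite{JS}. Vishik \cite{Vi} and Albritton, Bru\'e \& Colombo \cite{ABC,ABC2} realized it for fluids by using a force to sustain the profile, and Theorem \ref{forced} follows their strategy. The difficulty in Theorem \ref{dense} is to find an unstable profile without a force and for an arbitrary $F$, when there is no existence or regularity theory for the elliptic system.

We fill most of a ball with small disjoint cells. On each cell we construct a smooth equilibrium whose gradient is close in $L^2$ to a prescribed matrix, but lies in the linear region $|A|>R$ on the boundary. This is done by many small corrugations of Kuiper's type \cite{Ku}, applied to the boundary values only. A similar pushing of boundary values is used for proper holomorphic discs by Forstneri\v c \& Globevnik \cite{FG}. We then join the cells by Runge approximation without letting the gradient return to $|A|\le R$. For this we use two components in turn, as Alarc\'on \& L\'opez \cite{AL} do for proper minimal surfaces. The gradient may be very large between the cells, but $D^2F$ is bounded, so this small set hardly affects the second variation.

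\section{Stable equilibria and boundary corrugations}\label{s-cell}

In this section $m,n\ge2$. A field of symmetric operators is called \emph{elliptic} if its values satisfy the inequality in (\ref{LH}). We use the standard Schauder, $L^p$ and Morrey estimates for linear systems with elliptic coefficients and Dirichlet data \cite{ADN,GM}, and the parabolic Schauder and $L^p$ estimates \cite{So}. We also use G\aa rding's inequality: if $\A$ is elliptic, bounded and uniformly continuous, then for every $\epsilon>0$
\begin{equation}\label{garding}
\int\A[D\phi]\ge(\nu-\epsilon)\|D\phi\|_2^2-C_\epsilon\|\phi\|_2^2\qquad(\phi\in H^1_0).
\end{equation}

\subsection{The cell}
Let $Q$ be the unit disc if $n=2$. If $n\ge3$, let $Q$ be the solid torus
\[
\Big(\sqrt{x_1^2+x_2^2}-2\Big)^2+x_3^2+\dots+x_n^2<1.
\]
Both $Q$ and $\R^n\setminus\bar Q$ are connected. Let $d$ be the distance to $\partial Q$ and let $\vartheta=\arg(x_1+ix_2)$. In a collar of $\partial Q$ in $\bar Q$ these functions are smooth, $D\vartheta\cdot Dd=0$ and $|D\vartheta|\ge1/3$. The field $\partial_\vartheta=x_1\partial_2-x_2\partial_1$ is tangent to $\partial Q$ and has length at most $3$ there. Below, $\chi$ is a cutoff supported in such a collar and equal to $1$ near $\partial Q$.

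\begin{defn}
Let $c(\A)$ be the infimum of $\int_Q\A[D\phi]$ over $\phi\in H^1_0(Q;\R^m)$ with $\|D\phi\|_2=1$. A map $u\in C^\infty(\bar Q;\R^m)$ is a \emph{stable equilibrium} if $\dv\sigma(Du)=0$ and $c(D^2F(Du))>\nu/2$.
\end{defn}

Affine maps are stable equilibria, by Plancherel's theorem.

\begin{lem}\label{coerc}
Let $\A$ be continuous and elliptic on $\bar Q$ with $c(\A)>\nu/2$. If $\A_k\to\A$ in measure and $|\A_k-\A|\le\nu/4$, then $c(\A_k)>\nu/2$ for large $k$.
\end{lem}

\begin{proof}
Let $\|D\phi_k\|_2=1$. Along a subsequence, $\phi_k=\phi+\psi_k$ with $\psi_k\rightharpoonup0$ in $H^1_0$. Since $\A_kD\phi\to\A D\phi$ and $\psi_k\to0$ in $L^2$, (\ref{garding}) gives
\[
\int\A_k[D\phi_k]=\int\A[D\phi]+\int\A_k[D\psi_k]+o(1)\ge c(\A)\|D\phi\|_2^2+\tfrac{3\nu}4\|D\psi_k\|_2^2+o(1).
\]
As $\|D\phi\|_2^2+\|D\psi_k\|_2^2\to1$, we get $\liminf c(\A_k)\ge\min\{c(\A),3\nu/4\}$.
\end{proof}

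\subsection{Two operations on boundary values}
It is essential that the amplitude $\delta$ in the next lemma does not depend on the equilibrium.

\begin{lem}\label{small}
There is $\delta=\delta(F)>0$ with the following property. Let $u$ be a stable equilibrium. Let $g(\vartheta,s)\in\R^m$ be smooth and $2\pi$-periodic in both variables, with $|g|+|g_s|+|g_{ss}|\le\delta$. Then for all large integers $k$ there is a stable equilibrium $u_k$ with
\[
u_k=u+k^{-1}g(\vartheta,k\vartheta)\quad\text{on }\partial Q,
\]
and $Du_k\to Du$ in $L^2(Q)$.
\end{lem}

\begin{proof}
Constants $C,C_1$ depend only on $F$, whereas the meaning of ``$k$ large'' may depend on $u$ and $g$. For fields $P\in C^{1/2}(\bar Q)$ define
\[
|P|_k=\|P\|_\infty+k^{-1/2}[P]_{C^{1/2}},\qquad\|P\|_*^2=\sup_{x\in Q,\ 0<r\le1}r^{\frac12-n}\int_{Q\cap B_r(x)}|P|^2,
\]
\[
\|P\|_{(k)}=|P|_k+k^{1/4}\|P\|_*+k^{3/8}\|P\|_2.
\]
Products satisfy $\|P'P\|_{(k)}\le C|P'|_k\|P\|_{(k)}$.

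Let $\A=D^2F(Du)$, and let $v=\mathcal SP\in H^1_0$ solve $\dv(\A Dv+P)=0$. For large $k$,
\begin{align*}
\|Dv\|_2&\le(2/\nu)\|P\|_2,\\
\|Dv\|_*&\le C\|P\|_*+C_u\|Dv\|_2,\\
|Dv|_k&\le C\big(|P|_k+k^{1/4}\|Dv\|_*\big).
\end{align*}
The first line follows from stability. The second is the Morrey estimate, obtained by freezing coefficients and Campanato's iteration. In that argument the modulus of continuity of $\A$ only determines the radius at which the iteration starts, so it affects only $C_u$. The third line is the local Schauder estimate, interior or at the boundary, on balls of radius comparable to $1/k$. On these balls the rescaled coefficients have $C^{1/2}$ norm at most $C$ for large $k$, and the mean of $|Dv|^2$ is at most $Ck^{1/2}\|Dv\|_*^2$. Since $C_uk^{1/4}\le k^{3/8}$ for large $k$, we conclude that
\begin{equation}\label{S}
\|D\mathcal SP\|_{(k)}\le C\|P\|_{(k)}.
\end{equation}

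Put $w=k^{-1}\chi e^{-kd}g(\vartheta,k\vartheta)$. For large $k$ we have $|Dw|+k^{-1}|D^2w|\le C\delta e^{-kd}$. Also
\[
\int_{Q\cap B_r(x)}e^{-2kd}\le C\min\{r^n,r^{n-1}/k\}\le Cr^{n-\frac12}k^{-\frac12},\qquad\int_Qe^{-2kd}\le C/k.
\]
Hence $\|Dw\|_{(k)}\le C\delta$, and $\|D\mathcal S(\A Dw)\|_{(k)}\le C_1\delta$.

Let $\mathcal R(P)=\sigma(Du+P)-\sigma(Du)-\A P$. The derivatives of $F$ of order at least two are bounded, and $k^{-1/2}[Du]_{C^{1/2}}\le1$ for large $k$. Thus, on the unit ball of $\|\cdot\|_{(k)}$,
\[
\|\mathcal R(P)-\mathcal R(P')\|_{(k)}\le C\big(|P|_k+|P'|_k\big)\|P-P'\|_{(k)}.
\]
By (\ref{S}), if $\delta$ is small in terms of $F$, the map
\[
v\mapsto\mathcal S\big(\A Dw+\mathcal R(Dw+Dv)\big)
\]
is a contraction of $\{v\in H^1_0:\|Dv\|_{(k)}\le2C_1\delta\}$. Its fixed point gives a solution $u_k=u+w+v\in C^{1,1/2}(\bar Q)$ of $\dv\sigma(Du_k)=0$ with the required boundary values. Schauder theory makes $u_k$ smooth on $\bar Q$. Finally, $\|Du_k-Du\|_2\le Ck^{-3/8}$ and $\|Du_k-Du\|_\infty\le C\delta$. For small $\delta$, Lemma \ref{coerc} gives stability.
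\end{proof}

The second operation has large amplitude but takes place in the linear region. Let
\[
H_k=k^{-1}\chi\operatorname{Re}e^{k\Psi},\qquad\Psi=i\vartheta-|D\vartheta|\,d.
\]
On $\partial Q$ we have $D\Psi=iD\vartheta-|D\vartheta|Dd$, and so $D\Psi\cdot D\Psi=O(d)$. It follows that
\begin{equation}\label{wave}
k|H_k|+|DH_k|+|\Delta H_k|\le Ce^{-kd/4}\ \text{ in }Q,\qquad|DH_k|=|D\vartheta|\ge\tfrac13\ \text{ on }\partial Q.
\end{equation}
Write $e(\theta)=(\cos\theta,\sin\theta,0,\dots,0)\in\R^m$.

\begin{lem}\label{turn}
Let $\theta,\tilde\theta$ be smooth real $2\pi$-periodic functions of $\vartheta$ such that $\sin(\tilde\theta-\theta)$ never vanishes. Let $u$ be a stable equilibrium with $|e(\theta)^TDu|>R$ on $\partial Q$. Then there are stable equilibria $\tilde u$ with $|e(\tilde\theta)^TD\tilde u|>R$ on $\partial Q$ and with $\|D\tilde u-Du\|_2$ arbitrarily small.
\end{lem}

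\begin{proof}
Choose $\chi$ supported in a closed collar on which $|e(\theta)^TDu|>R$. For a constant $M$ put $w_k=Me(\theta+\pi/2)H_k$, and fix $p>n$. By (\ref{wave}), $Dw_k$ and $\Delta w_k$ tend to zero in $L^p$, and $e(\theta)^TDw_k=O(1/k)$.

By stability, the linearization of the equation at $u$ is an isomorphism from $W^{2,p}\cap H^1_0$ onto $L^p$. The inverse function theorem gives $v_k\to0$ in $W^{2,p}\cap H^1_0\subset C^1(\bar Q)$ with
\[
\dv\sigma(Du+Dv_k)=-\Delta w_k.
\]
These functions are smooth. Let $\tilde u=u+v_k+w_k$ with $k$ large. On the collar both $Du+Dv_k$ and $D\tilde u$ have norm greater than $R$, as one sees by multiplying by $e(\theta)^T$. Off the collar they coincide. Therefore
\[
\sigma(D\tilde u)=\sigma(Du+Dv_k)+Dw_k,\qquad D^2F(D\tilde u)=D^2F(Du+Dv_k)
\]
throughout $Q$, and $\tilde u$ is a stable equilibrium. On $\partial Q$,
\[
|e(\tilde\theta)^TD\tilde u|\ge\tfrac13M|\sin(\tilde\theta-\theta)|-\|Du\|_\infty-o(1).
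\]
It suffices to choose first $M$ and then $k$ large.
\end{proof}

\begin{thm}\label{cell}
For each $A\in\M^{m\times n}$ and $\epsilon>0$ there is a stable equilibrium $u=(u^1,\dots,u^m)$ with $\|Du-A\|_{L^2(Q)}<\epsilon$ and $|Du^2|>R$ on $\partial Q$.
\end{thm}

\begin{proof}
Identify the plane of the first two coordinates of $\R^m$ with $\mathbb C$. Let $r_j=\eta\sqrt j$, with $\eta=\eta(F)>0$ small. We construct stable equilibria $u_j$ and smooth $2\pi$-periodic functions $\gamma_j$ (complex) and $\theta_j$ (real) such that
\begin{equation}\label{ind}
u_j=Ax+\gamma_j(\vartheta)\ \text{on }\partial Q,\qquad|\gamma_j'-r_je^{i\theta_j}|<1,\qquad\|Du_j-A\|_2<\epsilon.
\end{equation}
Start with $u_0=Ax$ and $\gamma_0=\theta_0=0$.

The Bessel function $J_0(\alpha)=\frac1{2\pi}\int_0^{2\pi}e^{i\alpha\sin s}ds$ decreases from $1$ to $0$ between the origin and its first zero, and $1-J_0(\alpha)\ge c\alpha^2$ on this interval. Choose $\alpha_j$ in the interval with $J_0(\alpha_j)=r_j/r_{j+1}$. Then $c\alpha_j^2\le1/(j+1)$, so $r_{j+1}\alpha_j\le C\eta$. The function
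\[
g(\vartheta,s)=e^{i\theta_j(\vartheta)}\int_0^s\big(r_{j+1}e^{i\alpha_j\sin\tau}-r_j\big)\,d\tau
\]
is periodic in $s$, and $|g|+|g_s|+|g_{ss}|\le C\eta\le\delta$ for all $j$. Apply Lemma \ref{small} to $u_j$, and set
\[
\gamma_{j+1}=\gamma_j+k^{-1}g(\vartheta,k\vartheta),\qquad\theta_{j+1}=\theta_j+\alpha_j\sin k\vartheta.
\]
Since $\gamma_{j+1}'-r_{j+1}e^{i\theta_{j+1}}=\gamma_j'-r_je^{i\theta_j}+O(1/k)$, conditions (\ref{ind}) hold for $j+1$ when $k$ is large.

For a sufficiently large $j$ we have, on $\partial Q$,
\[
|e(\theta_j)^TDu_j|\ge\tfrac13\,e(\theta_j)\cdot\partial_\vartheta u_j\ge\tfrac13(r_j-1-3|A|)>R.
\]
Take an integer $L>\|\theta_j\|_\infty$ with $L\equiv1\pmod4$, and consider the angles $(1-l/L)\theta_j+l\pi/2$ for $l=0,\dots,L$. Consecutive angles differ by $\pi/2-\theta_j/L\in(0,\pi)$, and the last one gives the second coordinate vector. So $L$ applications of Lemma \ref{turn} finish the proof.
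\end{proof}

\section{The least Hessian and Condition (C)}\label{s-C}

By (\ref{inf}), $D^2F$ has compact range. Thus $\Gamma$ is well defined and locally Lipschitz, and $\Gamma(sB)=s^2\Gamma(B)$ for all real $s$. If $m=1$ or $n=1$, then $\Gamma\ge0$ by (\ref{LH}). Hence Condition (C) can fail only if $m,n\ge2$.

\begin{pro}\label{easy}
In Theorem \ref{main}, \emph{(d)$\Rightarrow$(c)$\Rightarrow$(a)$\Rightarrow$(b)}.
\end{pro}

\begin{proof}
Condition (C) extends to $\phi\in W^{1,\infty}_0(\Omega;\R^m)$ by approximation in $H^1$. It then gives $\frac{d^2}{ds^2}I(u+s\phi)\ge\int\Gamma(D\phi)\ge0$, which is (c). If (c) holds and $u,v$ are weak solutions with the same data, then for almost every $t$
\[
\frac12\frac d{dt}\|u-v\|_2^2=-\int_\Omega\langle\sigma(Du)-\sigma(Dv),Du-Dv\rangle\le0.
\]
This proves (a), and (b) is a special case of (a).
\end{proof}

\begin{lem}\label{lam}
Assume Condition \emph{(C)}. If $C_1,C_2$ have rank one and $s,t>0$, then $t\,\Gamma(C_1+sC_2)+s\,\Gamma(C_1-tC_2)\ge0$.
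\end{lem}

\begin{proof}
Split $0$ into $\pm C_1$, and then split these in the direction $C_2$. This gives a laminate of finite order with mass $\frac t{2(s+t)}$ at each of $\pm(C_1+sC_2)$ and mass $\frac s{2(s+t)}$ at each of $\pm(C_1-tC_2)$. It is the limit of the gradient distributions of a bounded sequence in $W^{1,\infty}_0$; see \cite[Section 3]{MS}. Apply Condition (C) to this sequence and use that $\Gamma$ is even.
\end{proof}

\subsection{The case of $2\times2$ matrices}

\begin{pro}
If $m=n=2$, Condition \emph{(C)} holds if and only if $F-\lambda\det$ is convex for some $\lambda$.
\end{pro}

\begin{proof}
Convexity of $F-\lambda\det$ means that $\Gamma\ge2\lambda\det$. This implies Condition (C), because $\int\det D\phi=0$.

Suppose there is no such $\lambda$. Since $\Gamma\ge0$ where $\det=0$, we have
\[
\sup_{\det B<0}\frac{\Gamma(B)}{\det B}>\inf_{\det B>0}\frac{\Gamma(B)}{\det B}.
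\]
Hence there are $\mu\in\R$ and $B_\pm$ with $\pm\det B_\pm>0$ and $\Gamma(B_\pm)<\mu\det B_\pm$. The determinant is indefinite on the plane spanned by $B_\pm$. So this plane has a basis of rank-one matrices with $\det(aC_1+bC_2)=ab$. After multiplying $B_\pm$ by nonzero numbers, we may assume that $B_+=C_1+sC_2$ and $B_-=C_1-tC_2$ with $s,t>0$. Then $t\Gamma(B_+)+s\Gamma(B_-)<\mu(ts-st)=0$, and Condition (C) fails by Lemma \ref{lam}.
\end{proof}

\section{General nonuniqueness by linear instability}\label{s-general}

From now on $0\in\Omega$, and $\rho=\sqrt{2\kappa t}$ with a parameter $\kappa>0$. For small $\kappa$, a pattern of size $\rho$ expands slowly compared with the growth of its unstable modes.

\begin{defn}
A smooth elliptic field $\A_0$ on $\R^n$ is \emph{unstable} if it is constant outside $B_1$ and $\int\A_0[D\phi]<0$ for some $\phi\in C_c^\infty(\R^n;\R^m)$.
\end{defn}

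\begin{thm}\label{general}
Assume $(\ref{LH})$ and let $\A_0$ be unstable. There is $\delta>0$ such that the following holds for $0<\kappa<\delta$. Let $\bar u$ be continuous on $\bar\Omega\times[0,1]$ and smooth except at $(0,0)$, and suppose that
\begin{itemize}
\item[(i)] $|D\bar u|+t^{1/2}|D^2\bar u|$ is bounded;
\item[(ii)] $D^2F(D\bar u(x,t))=\A(x/\rho)$ for $x$ in some ball $B_r\subset\subset\Omega$, where $\A=\A_0$ outside $B_1$ and $\|\A-\A_0\|_{C^1}<\delta$.
\end{itemize}
Let $E\in C^\infty(\bar\Omega\times[0,1];\R^m)$ vanish to infinite order at $t=0$. Then, for some $T>0$, the equation
\begin{equation}\label{pert}
\phi_t=\dv\big(\sigma(D\bar u+D\phi)-\sigma(D\bar u)\big)-E
\end{equation}
with zero initial-boundary data has a continuum of solutions in $H^1(\Omega_T)$ that are smooth on $\bar\Omega\times(0,T]$ and satisfy $\|D\phi(\cdot,t)\|_\infty\to0$ as $t\to0$.
\end{thm}

\begin{proof}
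\emph{A spectral gap.} Since $\A_0$ is constant outside $B_1$, a partition of unity and (\ref{garding}) give
\begin{equation}\label{G0}
\int\A_0[D\psi]\ge\tfrac\nu2\|D\psi\|_2^2-C_0\|\psi\|^2_{L^2(B_2)}\qquad(\psi\in H^1(\R^n)).
\end{equation}
Thus $\mu=\sup\{-\int\A_0[D\psi]:\|\psi\|_2=1\}$ is finite and positive. The symmetric operator $\dv(\A_0D\,\cdot)$ has at most countably many eigenvalues with eigenfunctions in $H^1(\R^n)$. Fix $\lambda\in(\frac34\mu,\mu)$ that is not one of them. Fix also $\psi_0\in C_c^\infty$ with $-\int\A_0[D\psi_0]>\lambda\|\psi_0\|_2^2$.

We claim that there is $\delta_0\in(0,1)$ with the following property. Let $\B$ be a bounded symmetric field on a bounded domain $\Omega'\supset B_{1/\delta_0}$. Suppose that $|\B-\A_0|\le\delta_0$ on $B_{1/\delta_0}$ and
\begin{equation}\label{G1}
\int\B[D\psi]\ge\tfrac\nu4\|D\psi\|_2^2-C_0\|\psi\|_{L^2(B_2)}^2-\delta_0\|\psi\|_2^2\qquad(\psi\in H^1_0(\Omega')).
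\end{equation}
Then $\dv(\B D\,\cdot)$ has no Dirichlet eigenvalue in
\begin{equation}\label{gap}
[\lambda-\delta_0,\lambda+\delta_0]\cup[\tfrac43\lambda,\infty).
\end{equation}
Otherwise take counterexamples with $\delta_0\to0$ and normalized eigenfunctions. By (\ref{G1}), the eigenvalues are bounded, and the eigenfunctions are bounded in $H^1$ and bounded away from zero in $L^2(B_2)$. A weak limit is then an eigenfunction of $\dv(\A_0D\,\cdot)$ on $\R^n$. Its eigenvalue is either $\lambda$ or at least $\frac43\lambda>\mu$, and both are impossible.

We require that $\delta\le\min\{\delta_0,\nu/4\}$ and that $\delta$ be so small that the inequality for $\psi_0$ holds with $\A$ in place of $\A_0$. Two more restrictions on $\delta$, also independent of $\bar u$, appear below.

Now let $\B=D^2F(D\bar u)$ and $L_t=\dv(\B(\cdot,t)D\,\cdot)$, with Dirichlet conditions on $\partial\Omega$. Choose smooth $\zeta_1,\zeta_2$ with $\zeta_1^2+\zeta_2^2=1$, where $\zeta_1$ is supported in $B_r$ and equals $1$ on $B_{r/2}$. We have
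\[
\sum_i\B[D(\zeta_i\phi)]=\B[D\phi]+\sum_i\B[\phi\otimes D\zeta_i].
\]
Apply the rescaled form of (\ref{G0}) to $\zeta_1\phi$, and apply (\ref{garding}) to $\zeta_2\phi$. This gives
\begin{equation}\label{G2}
\int_\Omega\B[D\phi]\ge\tfrac\nu4\|D\phi\|_2^2-C_0\rho^{-2}\|\phi\|^2_{L^2(B_{2\rho})}-C\|\phi\|_2^2,
\end{equation}
with $C$ independent of $t$. Choose $T_0>0$ so small that $C\rho^2\le\delta_0$ and $\rho\le r\delta_0$ for $t\le T_0$. The claim, applied on $\Omega'=\Omega/\rho$, shows that the spectrum of $\rho^2L_t$ misses (\ref{gap}) for $0<t\le T_0$.

\smallskip
\emph{A linear solution that starts from zero.} We use the Dirichlet quotient, as in \cite{AN}. For a nonzero solution of $\phi_t=L_t\phi$ put
\[
q(t)=-\rho^2\|\phi\|_2^{-2}\int_\Omega\B[D\phi].
\]
Then $q\le\frac43\lambda$ and $\frac d{dt}\log\|\phi\|_2=q/(2\kappa t)$. Differentiation gives
\[
\rho^2q'=2\kappa q+\frac{2\|\rho^2L_t\phi-q\phi\|_2^2}{\|\phi\|_2^2}-\frac{\rho^4\int\B_t[D\phi]}{\|\phi\|_2^2}.
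\]
By (ii) and the smoothness of $\bar u$ for $|x|\ge r$, we may decrease $T_0$ so that $\rho^2|\B_t|\le(\|D\A_0\|_\infty+1)\kappa$. At a time when $q=\lambda$, (\ref{G2}) gives $\rho^2\|D\phi\|_2^2\le4\nu^{-1}(C_0+1)\|\phi\|_2^2$. The spectral gap then yields
\[
\rho^2q'\ge2\delta_0^2-4\nu^{-1}(C_0+1)(\|D\A_0\|_\infty+1)\kappa>0,
\]
provided that $\delta$ is small. Hence the inequality $q>\lambda$ is preserved up to time $T_0$.

Set
\[
b=\frac\lambda{2\kappa},\qquad a=\tfrac43b,\qquad\gamma=\tfrac32b.
\]
For $t_j\to0$, solve the linear equation from time $t_j$ with datum a multiple of $\psi_0(x/\rho(t_j))$, normalized so that $\|\phi(T_0)\|_2=1$. On $[t_j,T_0]$ we have $\lambda<q\le\frac43\lambda$. Parabolic estimates allow us to pass to the limit. We obtain a solution $\phi_*$ of the linear equation on $(0,T_0]$, with zero lateral values, such that
\begin{equation}\label{two}
(t/T_0)^a\le\|\phi_*(t)\|_2\le(t/T_0)^b.
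\end{equation}

\smallskip
\emph{The nonlinear correction.} Fix $p=n+3$ and put
\[
N_t(\phi)=\|\phi\|_{W^{2,1}_p(\Omega\times(t/2,t))}+\|D\phi\|_{L^\infty(\Omega\times(t/2,t))}.
\]
We have $|D\B|\le Ct^{-1/2}$ and $|\B_t|\le Ct^{-1}$. So the local parabolic $L^p$ estimates hold uniformly after rescaling space by $\sqrt t$ and time by $t$. Together with the Sobolev embedding, they show that a solution of $\phi_t-L_t\phi=f$ with zero lateral values satisfies
\begin{equation}\label{loc}
N_t(\phi)\le Ct^{-\ell}\Big(\|f\|_{L^p(\Omega\times(t/4,t))}+\sup_{t/4<\tau<t}\|\phi(\tau)\|_2\Big).
\end{equation}
The constant $C$ may depend on $\kappa$ and $\bar u$, but the scaling exponent $\ell\ge0$ depends only on $n$. Our last restriction is $\lambda/(2\delta)\ge6\ell+4$, so that $b\ge6\ell+4$.

The evolution operator of $L_t$ from time $\tau$ to time $t$ has $L^2$ norm at most $(t/\tau)^a$. Let $T\le T_0$, and suppose that $\|f\|_{L^p(\Omega\times(t/2,t))}\le Kt^{\gamma+\ell+1}$ for $t\le T$. Since $\gamma>a$, Duhamel's integral from time $0$ converges. It defines a solution $Sf$ with $\|Sf(t)\|_2\le CKt^{\gamma+\ell+1}$. By (\ref{loc}),
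\begin{equation}\label{duh}
N_t(Sf)\le CKt^{\gamma+1},
\end{equation}
with $C$ independent of $T$.

Let $\mathcal N(\phi)=\dv\big(\sigma(D\bar u+D\phi)-\sigma(D\bar u)-\B D\phi\big)$. By (i) and Taylor's formula, if $N_t(\phi),N_t(\phi')\le1$, then
\[
\|\mathcal N(\phi)-\mathcal N(\phi')\|_{L^p(\Omega\times(t/2,t))}\le Ct^{-1}\big(N_t(\phi)+N_t(\phi')\big)N_t(\phi-\phi').
\]
Let $X$ be the Banach space of functions with zero lateral values and finite norm $\sup_{t\le T}t^{-\gamma}N_t(\psi)$. If $|s|\le1$ and $\|\psi\|_X\le1$, then $N_t(s\phi_*+\psi)\le Ct^{b-\ell}$ by (\ref{two}) and (\ref{loc}). Both $2(b-\ell)-1$ and $(b-\ell)+\gamma-1$ are at least $\gamma+\ell+1$. By (\ref{duh}), on the unit ball of $X$ the map
\[
\psi\mapsto S\big(\mathcal N(s\phi_*+\psi)-E\big)
\]
is bounded by $CT$ and has Lipschitz constant at most $CT$. For small $T$ it has a fixed point $\psi_s$.

The function $\phi_s=s\phi_*+\psi_s$ solves (\ref{pert}). The bound $N_t(\phi_s)\le Ct^{b-\ell}$ gives the stated behavior at $t=0$, and Schauder theory gives smoothness for $t>0$. Finally, if $s\ne s'$, then
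\[
\|\phi_s(t)-\phi_{s'}(t)\|_2\ge|s-s'|(t/T_0)^a-Ct^\gamma>0
\]
for all small $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forced}]
If (c) holds, the uniqueness argument of Proposition \ref{easy} applies unchanged. If (c) fails, then $\int D^2F(Du)[D\phi]<0$ for some Lipschitz $u$ and some $\phi\in W_0^{1,\infty}$. By approximation we may take $\phi\in C_c^\infty$ and $u$ smooth. After rescaling, and cutting off $u$ outside the support of $\phi$, we obtain $V\in C_c^\infty(B_1;\R^m)$ such that $\A_0=D^2F(DV)$ is unstable.

For small $\kappa$ put $\bar u=\rho V(x/\rho)$ and $f=\bar u_t-\dv\sigma(D\bar u)$. Then $|\bar u_t|+|f|\le C(|x|+\sqrt t)^{-1}$, so both are in $L^2(\Omega_T)$. Theorem \ref{general} with $E=0$ gives a continuum of solutions $\bar u+\phi$.
\end{proof}

To dispense with the force, note that $\rho U(x/\rho)$ solves $u_t=\dv\sigma(Du)$ exactly when
\begin{equation}\label{prof}
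\cE(U):=\dv\sigma(DU)+\kappa\big((y\cdot D)U-U\big)=0.
\end{equation}

\begin{thm}\label{profile}
Assume $(\ref{LH})$ and $(\ref{inf})$, and suppose that Condition \emph{(C)} fails. There is an unstable field $\A_0$ such that, for every $\delta>0$, equation $(\ref{prof})$ with some $\kappa\in(0,\delta)$ has a solution $U\in C^\infty(\R^n;\R^m)$ with the following properties:
\begin{itemize}
\item[(a)] $D^2F(DU)=\A_0$ outside $B_1$, and $\|D^2F(DU)-\A_0\|_{C^1}<\delta$;
\item[(b)] $\rho U(x/\rho)$ extends to a continuous function on $\R^n\times[0,\infty)$ that is smooth except at $(0,0)$.
\end{itemize}
\end{thm}

We prove this in the final section. First we deduce Theorem \ref{dense}, and with it Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{dense}]
Assume $x_0=0$. Take $\A_0$ from Theorem \ref{profile}, then $\delta$ from Theorem \ref{general}, and then $\kappa$ and $U$ from Theorem \ref{profile}. By (b) and homogeneity, $u^*=\rho U(x/\rho)$ satisfies
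\[
|Du^*|\le C,\qquad|u^*_t|+|D^2u^*|\le C(|x|+\sqrt t)^{-1}.
\]

We first adjust $g$ near the boundary. Let $d$ now be the distance to $\partial\Omega$, and insert a formal series $g+\sum_{j\ge2}c_jd^j$, with coefficients $c_j$ defined on $\partial\Omega$, into $\dv\sigma(Du)=0$. The coefficient of $d^{j-2}$ involves only $c_2,\dots,c_j$. In it, $c_j$ is multiplied by $j(j-1)$ times the matrix of the form $p\mapsto D^2F(Dg)[p\otimes Dd]$, which is invertible by (\ref{LH}). So the $c_j$ can be determined recursively. Borel's lemma gives a smooth $g_k$ such that $g_k=g$ on $\partial\Omega$, $\|g_k-g\|_{C^1}<1/k$, and $\dv\sigma(Dg_k)$ vanishes to infinite order on $\partial\Omega$.

Let $\chi\in C_c^\infty(B_5)$ equal $1$ on $B_4$. With small radii $r=r_k\to0$, put
\[
u_0^k=g_k+\chi(x/r)\big(g_k(0)+u^*(x,0)-g_k\big).
\]
These data have the required bounds, smoothness and convergence.

Fix $k$. On $\bar\Omega\setminus B_r$, the equation and the datum $u_0^k$ determine a formal power series in $t$. By induction, its coefficients of positive order vanish to infinite order on $\partial\Omega$. Borel's lemma gives a smooth function $u^o$ that has this Taylor series at $t=0$ and equals $g$ on $\partial\Omega\times[0,1]$. For $r<|x|<4r$, the solution $g_k(0)+u^*$ has the same Taylor series. Let $\zeta\in C_c^\infty(B_{3r})$ equal $1$ on $B_{2r}$, and set
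\[
\bar u=\zeta\,(g_k(0)+u^*)+(1-\zeta)u^o,\qquad E=\bar u_t-\dv\sigma(D\bar u).
\]
Then $E$ is zero for $|x|<2r$, is smooth, and vanishes to infinite order at $t=0$. Theorem \ref{general} gives a continuum of weak solutions $u=\bar u+\phi$ of (\ref{ibvp}) with datum $u_0^k$.

These solutions are smooth for $t>0$, so the energy identity holds between positive times. As $t\to0$, $Du(\cdot,t)\to Du_0^k$ boundedly and almost everywhere. Hence the identity also holds from time $0$.
\end{proof}

\section{The unstable profile: Proof of Theorem \ref{profile}}

We begin with some linear tools. Fix $\kappa>0$ and $p>n$. Put
\[
\cL=\Delta+\kappa(y\cdot D-1),\qquad N(A)=\sigma(A)-A.
\]
Then $\cE(U)=\cL U+\dv N(DU)$, and $N(A)=0$ for $|A|\ge R$. The scalar operator $\cL$ obeys the maximum principle.

Let $\cH$ be the space of functions $h=e^{\Delta/(2\kappa)}h_\infty$, where $h_\infty\colon\R^n\to\R$ is positively homogeneous of degree one and smooth away from the origin. Thus $\rho h(x/\rho)$ is the solution of the heat equation with datum $h_\infty$. Each $h\in\cH$ satisfies $\cL h=0$, has bounded gradient, and has $Dh-Dh_\infty\to0$ at infinity.

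For bounded $f$ supported in $\bar B_1$, solve $z_t-\Delta z=\rho^{-1}f(x/\rho)$ with zero datum by Duhamel's formula. By scaling, $z=\rho\,(\cG f)(x/\rho)$ for a function $\cG f$. The heat kernel bounds give
\begin{equation}\label{green}
\cL\cG f=-f,\qquad\|\cG f\|_{W^{1,\infty}(\R^n)}\le C_\kappa\|f\|_\infty.
\end{equation}
Extended by zero to $t<0$, $z$ solves the homogeneous heat equation near each $(x,0)$ with $x\ne0$. Hence every smooth $U$ of the form $h+\cG f$, with $h\in\cH^m$, has property (b) of Theorem \ref{profile}.

Call a compact set in $\R^n$ a \emph{Runge set} if its complement is connected. For $n\ge2$, a finite disjoint union of Runge sets is a Runge set, by the Mayer--Vietoris sequence. We use the Lax--Malgrange theorem \cite[Section 3.10]{Na} in the following form. For an elliptic operator with analytic coefficients on $\R^n$, every solution near a Runge set can be approximated on that set, together with any finite number of derivatives, by entire solutions.

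\begin{lem}\label{runge}
Let $n\ge2$.
\begin{itemize}
\item[(a)] Let $\cL f=0$ near a Runge set $K$, and let $\epsilon,M>0$. There is $h\in\cH$ with $|D^j(h-f)|<\epsilon$ on $K$ for $j\le3$ and with $\liminf_{|y|\to\infty}|Dh|>M$.
\item[(b)] If $G$ is a smooth bounded open set and $\bar G$ is a Runge set, then $\cH|_{\partial G}$ is dense in $W^{3-1/p,p}(\partial G)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) We may assume that $f$ is entire. Expand it in spherical harmonics. Each term $a(|y|)Y(y/|y|)$ solves the equation, and the series converges in $L^2_{loc}$, hence in $C^\infty_{loc}$. For a given $Y$, the radial equation has only a one-dimensional space of solutions bounded at the origin. So each term is a multiple of the nonzero function $e^{\Delta/(2\kappa)}(|y|Y)\in\cH$. A partial sum $h$ gives the approximation on $K$.

Let $\beta$ be the angle between $y$ and the first axis. The function $|y|\cos l\beta$ is smooth away from $0$, because $\cos l\beta$ is a polynomial in $y_1/|y|$. Its squared gradient is $\cos^2l\beta+l^2\sin^2l\beta\ge1$ for $l\ge1$. It is bounded by $|y|$ and tends weakly to zero as $l\to\infty$. So the corresponding $Y_l\in\cH$ tend to zero in $C^\infty_{loc}$. Replace $h$ by $h+(M+\|Dh\|_\infty+1)Y_l$ with $l$ large.

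(b) Let $g\in C^\infty(\R^n)$. Solve $\cL f_s=0$ in the $s$-neighborhood of $G$, with boundary values $g$. For small $s$, the maximum principle and the Schauder estimates bound $f_s$ uniformly in $C^4$. Thus $f_s-g=O(s)$ on $\partial G$, and $f_s\to g$ in $C^3(\partial G)$. Now apply (a) to $f_s$.
\end{proof}

\subsection*{Proof of Theorem \ref{profile}}
Since Condition (C) fails, $m,n\ge2$. By scaling, there is $\phi\in C_c^\infty(B_1;\R^m)$ with $\int\Gamma(D\phi)<0$. We construct $\A_0$ and $U$ in five steps.

\subsection*{Step 1}
Let $\epsilon>0$. By Vitali's theorem there are finitely many translated and dilated copies $Q_i$ of $Q$, of diameter less than $\epsilon$ and with disjoint closures in $B_1$, whose union $G$ satisfies $|B_1\setminus G|<\epsilon$. Choose $y_i\in Q_i$ and matrices $A_i$ with
\[
D^2F(A_i)[D\phi(y_i)]=\Gamma(D\phi(y_i)).
\]
Theorem \ref{cell}, rescaled to each cell, gives $u\in C^\infty(\bar G;\R^m)$ that is a stable equilibrium on each $Q_i$, with
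\[
\sum_i\|Du-A_i\|^2_{L^2(Q_i)}<\epsilon^2,\qquad|Du^2|>R\quad\text{on }\partial G.
\]
Let $\A_0=D^2F(Du)$ in $G$, and let $\A_0$ be the identity elsewhere. This field is elliptic, and it is smooth because $|Du|>R$ near $\partial G$. Moreover
\[
\int\A_0[D\phi]\le\int\Gamma(D\phi)+C\epsilon,
\]
where $C$ depends only on $F$ and $\phi$. We fix $\epsilon$ so small that $\A_0$ is unstable.

Choose $\eta\in(0,1/2)$ and a set $G'=\{y\in G:\operatorname{dist}(y,\partial G)>s\}$, with $s$ small, such that $|Du^2|\ge R+4\eta$ on $\bar G\setminus G'$. Such inner parallel sets are again unions of discs or solid tori, so their closures are Runge sets.

\subsection*{Step 2}
Let $\delta>0$ be given. By stability and the implicit function theorem in $W^{3,p}(G)\subset C^2(\bar G)$, for small $\kappa$ there is a smooth solution of
\[
\cE(v)=0\ \text{ in }G,\qquad v=u\ \text{ on }\partial G,
\]
and $v\to u$ in $C^2(\bar G)$ as $\kappa\to0$. Fix $\kappa<\delta$ so small that $-\cE'(v)$ is coercive on $H^1_0(G)$, hence also on $H^1_0(G')$, and
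\begin{equation}\label{v}
\|D^2F(Dv)-\A_0\|_{C^1(\bar G)}<\delta/2,\qquad|Dv^2|\ge R+3\eta\ \text{ on }\bar G\setminus G'.
\end{equation}

For $z$ near $v$ in $W^{3,p}(G')$, the field $N(Dz)$ is supported in a fixed compact subset of $G'$. Let $f_z=\dv N(Dz)$, extended by zero to $\R^n$. The map $z\mapsto f_z$ is of class $C^1$ into $L^\infty$. The function
\[
h_0=v-\cG f_v
\]
is smooth on $\bar G$ and satisfies $\cL h_0=0$ there.

\subsection*{Step 3}
We claim that there are $h\in\cH^m$, arbitrarily close to $h_0$ in $C^3(\bar G')$, such that
\begin{equation}\label{avoid}
|Dh+D\cG f_v|\ge R+2\eta\qquad\text{on }\R^n\setminus G'.
\end{equation}
Put $R_1=R+1+\|D\cG f_v\|_\infty$.

We first choose $h^1$. Transfer the waves $H_k$ of (\ref{wave}) to the cells by the scaling that preserves gradients. Let $\tilde H_k$ solve $\cL\tilde H_k=0$ in $G$ with $\tilde H_k=H_k$ on $\partial G$. Since $\cL H_k\to0$ in $L^p$, we have $\tilde H_k-H_k\to0$ in $C^1(\bar G)$. In particular $\tilde H_k\to0$ uniformly, and hence in $C^3(\bar G')$.

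Take first $M$ and then $k$ large. The solution $h_0^1+M\tilde H_k$ is then as close as we wish to $h_0^1$ in $C^3(\bar G')$, and its gradient has norm greater than $R_1$ on $\partial G$. By continuity the same bound holds on $\partial G''$ for some inner parallel set $G''$ with $G'\subset\subset G''\subset\subset G$. Lemma \ref{runge}(a), applied on $\bar G''$, gives $h^1\in\cH$, close to $h_0^1$ in $C^3(\bar G')$, such that the open set
\[
V=\{y:|Dh^1(y)|>R_1\}
\]
contains $\partial G''$ and the exterior of some ball.

The first derivatives of $h^1$ are annihilated by $\Delta+\kappa\,y\cdot D$. So $|Dh^1|^2$ is a subsolution for this operator, and $V$ has no bounded component. Hence $V$ is connected. The set
\[
Z=\R^n\setminus(V\cup G'')
\]
is compact and disjoint from $\bar G''$. Its complement is connected, because each component of $G''$ meets $V$. Thus $\bar G''\cup Z$ is a Runge set.

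We now choose $h^2$. Since $\cL y_1=0$, Lemma \ref{runge}(a) gives $h^2\in\cH$ that approximates $h_0^2$ on $\bar G''$ and $(R_1+1)y_1$ on $Z$, with three derivatives. For $j\ge3$ let $h^j\in\cH$ approximate $h_0^j$ on $\bar G''$.

If the approximations are close enough, (\ref{v}) shows that the second row of $Dh+D\cG f_v$ has norm at least $R+2\eta$ on $G''\setminus G'$. Every point outside $G''$ lies in $V$ or in $Z$, and there $|Dh^1|>R_1$ or $|Dh^2|>R_1$. This proves (\ref{avoid}).

\subsection*{Step 4}
We next correct the approximation error. For $z$ near $v$ in $W^{3,p}(G')$ define
\[
\Xi(z)=\big(\cE(z),\,(z-\cG f_z)|_{\partial G'}\big)\in\mathcal Y:=W^{1,p}(G')\times W^{3-1/p,p}(\partial G').
\]
This is a $C^1$ map with $\Xi(v)=(0,h_0|_{\partial G'})$.

By Step 2, $\psi\mapsto(\cE'(v)\psi,\psi|_{\partial G'})$ is an isomorphism onto $\mathcal Y$. The remaining part of $\Xi'(v)$ is compact, by (\ref{green}) and interior regularity, because the sources stay away from $\partial G'$. So the range of $\Xi'(v)$ is closed and has finite codimension. Its sum with $\{0\}\times\cH^m|_{\partial G'}$ is therefore closed. This sum is also dense, because $\cE'(v)$ is onto and Lemma \ref{runge}(b) applies.

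Consequently there is a finite-dimensional space $W\subset\cH^m$ such that the map
\[
(z,w)\mapsto\Xi(z)-(0,w|_{\partial G'}),\qquad w\in W,
\]
has a surjective derivative at $(v,0)$. By the implicit function theorem, for every $h\in\cH^m$ close enough to $h_0$ in $C^3(\bar G')$ there are $z$ and $w\in W$ with
\begin{equation}\label{match}
\cE(z)=0\ \text{ in }G',\qquad z-\cG f_z=h+w\ \text{ on }\partial G',
\end{equation}
and $(z,w)\to(v,0)$ as $h\to h_0$ in $C^3(\bar G')$. The size of $h$ outside $G'$ plays no role here.

\subsection*{Step 5}
Take $h$ from Step 3 and $(z,w)$ from Step 4, and define
\[
U=h+w+\cG f_z\qquad\text{on }\R^n.
\]
By (\ref{match}), $z-\cG f_z$ and $h+w$ are annihilated by $\cL$ in $G'$ and have the same boundary values. So $U=z$ in $G'$.

The space $W$ is fixed and finite-dimensional, and its elements have bounded gradients. Together with (\ref{green}), this shows that
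\[
\|Dw\|_{L^\infty(\R^n)}+\|D\cG(f_z-f_v)\|_{L^\infty(\R^n)}<\eta
\]
if $h$ is close enough to $h_0$ in $C^3(\bar G')$. Then (\ref{avoid}) gives $|DU|>R$ outside $G'$. Hence
\[
\dv N(DU)=f_z=-\cL U\qquad\text{on }\R^n,
\]
which is (\ref{prof}). Elliptic regularity shows that $U$ is smooth.

Outside $G'$, both $D^2F(DU)$ and $\A_0$ are the identity. Inside $G'$, they differ by less than $\delta$ in $C^1$, by (\ref{v}), once $z$ is close enough to $v$. This is property (a). Property (b) holds because $U-\cG f_z\in\cH^m$. This completes the proof of Theorem \ref{profile}. \qed

\end{document}
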